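\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{itemsep=0pt,topsep=2pt,label=\textup{(\roman*)}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{\bf\large Strong approximation for frieze patterns and cluster varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a strong approximation theorem for the cluster variety of any connected quiver of infinite mutation type without multiple arrows. When the quiver is locally acyclic, the integer friezes are dense among the friezes over the profinite integers, and the positive integer friezes are subject to exactly one further congruence condition, which comes from quadratic reciprocity.

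In particular, let $k$ and $n$ be coprime with $(k-2)(n-k-2)>4$. For every $N$, each tame $\SL_k$-frieze of width $n$ modulo $N$ lifts to an integer frieze of the same width. The lift can be chosen totally positive unless $4$ divides $N$ and an explicit sign equals $-1$. The inequality is sharp. This contrasts with the case $k=2$, where Short, Van Son, and Zabolotskii found a topological obstruction to lifting.
\end{abstract}

\section{Introduction}

In this paper we determine which frieze patterns modulo $N$ are reductions of integer frieze patterns, and which are reductions of positive ones. We do so for every $N$, for a class of friezes that includes the $\SL_k$-friezes of all Grassmannians of infinite mutation type.

All rings are commutative with identity, and $k$ and $n$ are integers with $2\leq k\leq n-2$. As in \cite{SVZ}, we identify a frieze with its extension to a tiling of the plane.

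\begin{definition}
A \emph{tame $\SL_k$-frieze of width $n$} over a ring $R$ is an array $(m_{i,j})_{i,j\in\Z}$ in $R$ whose contiguous $k\times k$ minors are $1$, whose contiguous $(k+1)\times(k+1)$ minors are $0$, and which satisfies
\[
m_{i,j}=\begin{cases}0&\text{if $0\leq i-j\leq k-2$ or $n\leq i-j\leq n+k-2$,}\\ 1&\text{if $i-j=k-1$ or $i-j=n-1$.}\end{cases}
\]
\end{definition}

For $k=2$ these are the tame regular friezes of width $n$ of \cite{SVZ}. (Many authors call $n-k-1$ the width.) Friezes correspond to $\SL_k(R)$-orbits of \emph{paths}, by which we mean sequences $(v_i)$ in $R^k$ with
\begin{equation}\label{eq:path}
\det(v_i,\dots,v_{i+k-1})=1\quad\text{and}\quad v_{i+n}=(-1)^{k-1}v_i .
\end{equation}
The entries are $m_{i,j}=\det(v_j,\dots,v_{j+k-2},v_i)$; see Lemma~\ref{lem:path}. We call an integer frieze \emph{positive} if it is totally positive, that is, if $\det(v_{i_1},\dots,v_{i_k})>0$ whenever $1\leq i_1<\dots<i_k\leq n$. All entries between the two rows of $1$'s are then positive integers.

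For $k=2$ the picture is complete. Conway and Coxeter \cite{CC} matched positive friezes with triangulated polygons. Short, Van Son, and Zabolotskii \cite{SVZ} modelled friezes over any ring by paths in Farey complexes, and proved that a frieze over $\Z/N\Z$ lifts to $\Z$ exactly when its path can be contracted to a point by deleting spurs and triangles.

Higher friezes were developed in \cite{BR,MOST,BFGST}, and Peterson and Serhiyenko \cite{PS} described the integer ones by paths. Much less is known about their arithmetic. For cluster algebras of finite type there are finitely many positive friezes \cite{GM,Mu2}, and Zhang \cite{Zh} completed their enumeration. Felikson and Tumarkin \cite{FT} classified those that come from surfaces. Morier-Genoud \cite{MG} showed that there are infinitely many positive $\SL_3$-friezes of each width $n\geq9$. Recently de Saint Germain and Zhang \cite{SZ} proved Zariski density of the positive integral points on a family of surfaces that includes the rank two cluster varieties of indefinite type.

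Here we ask which congruence classes the integer points actually reach. The best-known question of this kind concerns the Markoff surface, where the work of Bourgain, Gamburd, and Sarnak \cite{BGS} and Chen \cite{Ch} settles the case of a large prime modulus. Our first theorem answers the question for friezes of a fixed width and all moduli.

\begin{theorem}\label{thm:slk}
Let $k$ and $n$ be coprime with $(k-2)(n-k-2)>4$. Let $N\geq2$, and let $\F$ be a tame $\SL_k$-frieze of width $n$ over $\Z/N\Z$.
\begin{enumerate}
\item The frieze $\F$ lifts to a tame $\SL_k$-frieze of width $n$ over $\Z$.
\item If $4\nmid N$, then the lift can be chosen positive.
\item If $4\mid N$, then $\F$ has a sign $\eps(\F)=\pm1$, determined by $\F$ modulo $4$, and $\F$ has a positive lift if and only if $\eps(\F)=1$. Both signs occur.
\end{enumerate}
If instead $(k-2)(n-k-2)<4$, then \textup{(i)} fails for some $\F$ whenever $N$ is a sufficiently large prime.
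\end{theorem}

Equality $(k-2)(n-k-2)=4$ holds only for $(k,n)=(3,9)$, $(4,8)$, and $(6,9)$, so the theorem covers every coprime pair. For an example with $(k,n)=(3,10)$, take the path that runs three times through the standard basis $e_1,e_2,e_3$ and then visits $e_1-e_2+e_3$. Its frieze has entries $0$ and $\pm1$. For each $N$ not divisible by $4$, this frieze is congruent modulo $N$ to a positive frieze of width $10$.

Theorem~\ref{thm:slk} is a case of a result about cluster algebras. Let $Q$ be a quiver without loops or 2-cycles, with mutable vertices $1,\dots,r$ and possibly some frozen vertices. Its cluster algebra $\A$ is the ring generated by all cluster variables, the frozen variables, and the inverses of the frozen variables.

\begin{definition}
A \emph{frieze on $Q$} over a ring $R$ is a homomorphism $\A\longrightarrow R$ that sends each frozen variable to $1$. If the frozen variables are sent instead to a prescribed tuple $c$ of nonzero rationals, we speak of a frieze \emph{with coefficients $c$}. A frieze over a subring of $\Q$ is \emph{positive} if all cluster variables have positive values.
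\end{definition}

\begin{definition}
The quiver $Q$ is \emph{admissible} if its mutable part is connected, has no multiple arrows, and has an infinite mutation class.
\end{definition}

Let $\Sigma$ be a seed, with variables $x_i$ and with $b_{ij}=-b_{ji}$ arrows from $i$ to $j$. We often write $x_i$ for the value of a frieze at $x_i$. For a field $K\supseteq\Q$, let $T_\Sigma(K)$ be the set of friezes over $K$ with coefficients $c$ for which no $x_i$ vanishes. The Laurent phenomenon \cite{FZ1} identifies $T_\Sigma(K)$ with $(K^\times)^r$. For each place $v$ of $\Q$ and $\phi\in T_\Sigma(\Q_v)$ we use Hilbert symbols to define
\begin{equation}\label{eq:sign}
\eps_v(\phi)=\prod_{i=1}^r(x_i,-1)_v\prod_{i<j}(x_i,x_j)_v^{\,b_{ij}}\in\{\pm1\},
\end{equation}
where the second product runs over all pairs of vertices. That product comes from Fock and Goncharov's class in $K_2$ \cite{FG}, and the first product corrects it so that $\eps_v$ is independent of the seed. The following is the principal result of the paper.

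\begin{theorem}\label{thm:main}
Let $Q$ be admissible, let $S$ be a finite set of primes containing $2$, and let the coefficients $c$ be units of $\Z[1/S]$. For each $p\in S$, let $\Omega_p$ be a nonempty open subset of $T_\Sigma(\Q_p)$. Then there is a frieze on $Q$ over $\Z[1/S]$ with coefficients $c$ that lies in every $\Omega_p$. It can be chosen positive if $c$ is positive and $\prod_{p\in S}\eps_p(\xi_p)=1$ for some points $\xi_p\in\Omega_p$.
\end{theorem}

To treat all friezes modulo $N$ we must also control points outside the tori $T_\Sigma$. We call $Q$ \emph{locally acyclic} if, for each homomorphism from $\A$ to a field, there is a seed in which the vertices whose variables vanish span no oriented cycle. This holds for quivers that are locally acyclic in Muller's sense \cite{Mu1}, including acyclic quivers and the quivers of Grassmannians \cite{MS}. We will see that $\eps_2$ then extends to all friezes over $\Z_2$ and depends only on their reductions modulo $4$. We call it the \emph{sign}.

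\begin{theorem}\label{thm:lift}
Let $Q$ be admissible and locally acyclic, and let $\F$ be a frieze on $Q$ over $\Z/N\Z$. Then $\F$ lifts to $\Z$ if and only if, for each prime power $p^a$ exactly dividing $N$, the reduction of $\F$ modulo $p^a$ lifts to $\Z_p$. It lifts to a positive integer frieze if and only if, in addition, either $N$ is odd or the lift to $\Z_2$ can be chosen with sign $1$.
\end{theorem}

The sign is a Brauer--Manin obstruction for integral points, of the kind studied in \cite{CX}, and the theorem says that there is no other obstruction. It applies to tame $\SL_k$-friezes of width $n$ whenever $(k-2)(n-k-2)>4$, whether or not $k$ and $n$ are coprime. We do not treat the three pairs for which equality holds.

We give two applications. The first shows how far positive friezes are from the situation of Conway and Coxeter, whose induction starts from an entry $1$ in the first nontrivial row.

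\begin{corollary}\label{cor:dense}
The positive integer friezes on an admissible quiver are Zariski dense in $T_\Sigma$. In particular, if $(k-2)(n-k-2)>4$, then there are positive $\SL_k$-friezes of width $n$ in which all entries between the rows of $1$'s exceed any given bound.
\end{corollary}

The second application uses coefficients. Carter and Keller \cite{CK} wrote every matrix in $\SL_3(\Z)$ as a product of $48$ elementary matrices, and the smallest published bound that we know of is $37$ \cite{Ni}.

\begin{theorem}\label{thm:18}
Every matrix in $\SL_3(\Z)$ is a product of at most $18$ elementary matrices.
\end{theorem}

Here is the idea behind Theorem~\ref{thm:main}. If the values of a cluster are squarefree and pairwise coprime away from $S$, then integrality amounts to one congruence for each of their prime factors. Dirichlet's theorem lets us satisfy all but the last of these. We then move to a distant seed by mutating repeatedly along a double arrow. This multiplies one side of the last congruence by powers of a number that we have arranged to generate the squares modulo the last prime. The remaining sign is supplied by reciprocity.

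The combination of Dirichlet's theorem, powers of a $2\times2$ matrix, and reciprocity goes back to Bass, Milnor, and Serre \cite{BMS} and Carter and Keller \cite{CK}. Primitive roots were used for a related purpose by Cooke and Weinberger \cite{CW}. We avoid Artin's conjecture by the method of Gupta and Murty \cite{GuMu} and Heath-Brown \cite{HB}, so all our results are unconditional.

\section{Friezes on quivers}\label{sec:local}

In this section we establish the local properties of friezes and of the sign. Throughout Sections~\ref{sec:local} to~\ref{sec:main}, the quiver $Q$ is admissible.

Write $[b]_+=\max(b,0)$. For a mutable vertex $\nu$ of a seed, let
\[
P_\nu^+=\prod_i x_i^{[b_{i\nu}]_+},\qquad P_\nu^-=\prod_i x_i^{[b_{\nu i}]_+},\qquad P_\nu=P_\nu^++P_\nu^-,\qquad y_\nu=\frac{P_\nu^+}{P_\nu^-}=\prod_ix_i^{b_{i\nu}}.
\]
Mutation at $\nu$ replaces $x_\nu$ by $x_\nu'=P_\nu/x_\nu$, reverses the arrows at $\nu$, and replaces $b_{ij}$, for $i,j\neq\nu$, by
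\begin{equation}\label{eq:mut}
b_{ij}+[b_{i\nu}]_+[b_{\nu j}]_+-[b_{j\nu}]_+[b_{\nu i}]_+ .
\end{equation}
We apply this rule to pairs of frozen vertices too.

Mutation keeps the mutable part connected, so $\nu$ has a mutable neighbour, and $P_\nu$ remains a nonzero polynomial when the frozen variables are given the values $c$. Hence mutation is a birational change of coordinates. It follows that $T_\Sigma(\Q_v)\cap T_{\Sigma'}(\Q_v)$ is open and dense in $T_\Sigma(\Q_v)$ for any seeds $\Sigma$ and $\Sigma'$. Here friezes carry the topology of pointwise convergence, which on $T_\Sigma(\Q_v)$ is the usual topology.

The first lemma is a simple case of a result in \cite{BFZ}.

\begin{lemma}\label{lem:chart}
Let $E$ be a set of pairwise nonadjacent mutable vertices of a seed, and let $\Lambda=\Z[x_j^{\pm1}:j\notin E]$. Then
\[
\A[x_j^{-1}:j\notin E]=\Lambda[x_i,x_i':i\in E]\big/(x_ix_i'-P_i:i\in E).
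\]
\end{lemma}
\begin{proof}
For $i\in E$ we have $P_i\in\Lambda$, and $P_i$ is unaffected by mutations at other vertices of $E$. The ring on the right is spanned over $\Lambda$ by the monomials that involve at most one of $x_i$ and $x_i'$ for each $i$. These are linearly independent in the ring on the left, so the right side embeds in the left.

Now write $f\in\A$ as $\sum_{e\in\Z^E}f_ex^e$ with $f_e\in\Lambda$. Fix $e$, and mutate at each $i$ with $e_i<0$. The Laurent phenomenon in the new seed gives $f_e\prod_{e_i<0}P_i^{e_i}\in\Lambda$. Therefore $f_ex^e$ belongs to the right side.
\end{proof}

We use the standard properties of Hilbert symbols \cite[Chapter III]{Se}. In particular, $\prod_v(a,b)_v=1$ for $a,b\in\Q^\times$. For units $u,w\in\Z_p^\times$ we have
\begin{equation}\label{eq:hilbert}
(p^eu,w)_p=\Big(\frac wp\Big)^e\quad\text{if $p$ is odd},\qquad (2^eu,w)_2=(-1)^{(u-1)(w-1)/4+e(w^2-1)/8}.
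\end{equation}

\begin{lemma}\label{lem:inv}
If $\phi\in T_\Sigma(\Q_v)\cap T_{\Sigma'}(\Q_v)$, then $\Sigma$ and $\Sigma'$ give the same value of $\eps_v(\phi)$.
\end{lemma}
\begin{proof}
Both values are locally constant in $\phi$. We can therefore assume that $\phi$ lies in the tori of all seeds along a sequence of mutations from $\Sigma$ to $\Sigma'$, and it suffices to consider one mutation, at $\nu$. Let $a=P_\nu^+$ and $b=P_\nu^-$, so that $x_\nu x_\nu'=a+b$. By \eqref{eq:mut}, the quotient of the two values is
\[
(a+b,-1)_v\,(a+b,ab)_v\,(a,b)_v=\Big(\frac a{a+b},\frac b{a+b}\Big)_v=1,
\]
because $(x,x)_v=(x,-1)_v$ and $(x,1-x)_v=1$.
\end{proof}

Suppose that $Q$ is locally acyclic. Given a homomorphism from $\A$ to a field, choose a seed in which the set $E$ of vertices with vanishing variables spans no oriented cycle. Then no two vertices of $E$ are adjacent. Indeed, if there is an arrow $i\to j$ within $E$, then $P_j^+=0$ and $P_j=x_jx_j'=0$, so $P_j^-=0$. Thus an arrow leads from $j$ to another vertex of $E$, and by repeating this we obtain an oriented cycle. We say that such a seed is \emph{adapted} to the homomorphism.

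\begin{lemma}\label{lem:local}
Suppose that $Q$ is locally acyclic, and let $\Sigma$ be any seed.
\begin{enumerate}
\item For any coefficients, $T_\Sigma(\Q_p)$ is dense in the set of friezes over $\Q_p$.
\item Let $\phi$ be a frieze over $\Z_p$ and let $a\geq1$. The friezes over $\Z_p$ that are congruent to $\phi$ modulo $p^a$ form an open set of friezes over $\Q_p$.
\item Let $\phi$ be a frieze over $\Z_p$ that lies in $T_\Sigma(\Q_p)$. If $p$ is odd, then $\eps_p(\phi)=1$. If $p=2$, then $\eps_2(\phi)$ depends only on $\phi$ modulo $4$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), take a seed adapted to the given frieze. Then $x_i=P_i=0$ for $i\in E$. Perturb the mutable values $x_j$, for $j\notin E$, so that each $P_i$ becomes small and nonzero. If $x_i'\neq0$, keep $x_i'$ and put $x_i=P_i/x_i'$. Otherwise choose $x_i$ and $x_i'$ both small with product $P_i$. By Lemma~\ref{lem:chart}, this defines a nearby frieze in the torus of the adapted seed. A further perturbation moves it into $T_\Sigma(\Q_p)$.

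For (ii) and (iii), take a seed adapted to the reduction of $\phi$ modulo $p$. The values $x_j$ are units for $j\notin E$. By Lemma~\ref{lem:chart}, the condition in (ii) need only be checked on the finitely many elements $x_j$, $x_i$, and $x_i'$, so it is open.

For (iii), we can now assume that $\phi$ lies in the torus of the adapted seed. Since the vertices of $E$ are nonadjacent, \eqref{eq:sign} becomes
\begin{equation}\label{eq:split}
\eps_p(\phi)=\eps'\prod_{i\in E}(x_i,-y_i)_p=\eps'\prod_{i\in E}(x_i,1-x_iw_i)_p,\qquad w_i=x_i'/P_i^-\in\Z_p,
\end{equation}
where $\eps'$ is a product of symbols in $-1$ and the units $x_j$. For odd $p$, each factor is $1$ by \eqref{eq:hilbert}. For $p=2$, the factor $\eps'$ depends only on the $x_j$ modulo $4$, and \eqref{eq:hilbert} gives
\begin{equation}\label{eq:two}
(x_i,1-x_iw_i)_2=\begin{cases}-1&\text{if $x_i\equiv2$ and $w_i\equiv2$ or $3\pmod4$,}\\ 1&\text{otherwise.}\end{cases}
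\end{equation}
This proves (iii).
\end{proof}

We can now define the \emph{sign} of any frieze $\phi$ over $\Z_2$ to be $\eps_2(\psi)$, where $\psi\in T_\Sigma(\Q_2)$ is any frieze over $\Z_2$ that is congruent to $\phi$ modulo $4$. Formulas \eqref{eq:split} and \eqref{eq:two} compute it from $\phi$ modulo $4$.

\section{Double arrows}\label{sec:double}

Here we construct a sequence of seeds $\Sigma_0,\Sigma_1,\dotsc$ and study the change of coordinates between them $p$-adically. The \emph{odd graph} of a seed has the mutable vertices as its vertices, with an edge between $i$ and $j$ when $b_{ij}$ is odd.

\begin{lemma}\label{lem:odd}
In every seed, the odd graph is connected, and $\gcd(b_{1i},\dots,b_{ri})=1$ for each mutable vertex $i$.
\end{lemma}
\begin{proof}
Both statements hold for $Q$. Mutation at $\nu$ negates the arrows at $\nu$ and changes each other $b_{ji}$ by a multiple of $b_{\nu i}$, so it preserves the greatest common divisor. It changes the parity of $b_{ij}$ only if $b_{i\nu}$ and $b_{\nu j}$ are both odd, and then $i$ and $j$ remain connected through $\nu$.
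\end{proof}

Given a seed $\Sigma_0$ with $b_{12}=2$, let $\Sigma_{t+1}$ be obtained from $\Sigma_t$ by mutating at $1$ and then exchanging the labels $1$ and $2$. Each $\Sigma_t$ has $b_{12}=2$, and we write its variables as $(u_t,u_{t+1},x_3,x_4,\dotsc)$.

\begin{lemma}\label{lem:seed}
After relabelling the mutable vertices, we can choose $\Sigma_0$ so that in $\Sigma_t$, for all $t\geq0$ and $j\geq3$,
\[
b_{2j}=a_j+td_j\quad\text{and}\quad b_{j1}=a_j+(t+1)d_j,
\]
where $a_j,d_j\geq0$, and $d_j>0$ for some mutable $j$. The numbers $b_{ij}$ with $i,j\geq3$ are independent of $t$.
\end{lemma}
\begin{proof}
Start from any seed with $b_{12}=2$, fix $j\geq3$, and let $f_t$ be the value of $b_{2j}$ in $\Sigma_t$. Then $b_{j1}=f_{t+1}$ in $\Sigma_t$, and \eqref{eq:mut} gives $f_{t+2}=2[f_{t+1}]_+-f_t$. The differences $f_{t+1}-f_t$ are nondecreasing, and they increase at each negative term. So only finitely many terms are negative, and $(f_t)$ is eventually an arithmetic progression of nonnegative integers. If its difference is $0$, then running the recurrence backwards gives $f_0=f_1\geq0$.

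It is therefore enough to find a seed with $b_{12}=2$ and a mutable vertex for which the condition $f_0=f_1\geq0$ fails; we can then replace $\Sigma_0$ by a later seed. The last assertion follows from \eqref{eq:mut}, because all arrows out of $1$ then go to $2$.

Since the mutation class is infinite, arrow multiplicities in the mutable part are unbounded. Hence there is a seed in which they are all at most $2$, with mutable vertices $i,\nu,j$ such that $b_{i\nu},b_{\nu j}>0$ and $b_{ij}+b_{i\nu}b_{\nu j}\geq3$.

If $b_{i\nu}=2$, take $(1,2)=(i,\nu)$. For the third vertex, $f_0=f_1$ would mean $b_{\nu j}=b_{ji}$, so that $b_{ij}+2b_{\nu j}=b_{\nu j}\leq2$, which is false. If $b_{\nu j}=2$, take $(1,2)=(\nu,j)$ and argue in the same way. Otherwise $b_{i\nu}=b_{\nu j}=1$ and $b_{ij}=2$. Then take $(1,2)=(i,j)$, and the third vertex has $f_0=-1$.
\end{proof}

Fix this seed $\Sigma_0$, and write $T=T_{\Sigma_0}$. Until the end of Section~\ref{sec:main}, the symbols $b_{ij}$ and $y_i$ refer to $\Sigma_0$. Put $A=\prod_{j\geq3}x_j^{a_j}$ and $D=\prod_{j\geq3}x_j^{d_j}$. The exchange relations read
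\begin{equation}\label{eq:kron}
u_{t+2}u_t=u_{t+1}^2+AD^{t+1}.
\end{equation}
As for the Kronecker quiver \cite{CZ}, they can be linearised. From $u_{t+3}u_{t+1}-u_{t+2}^2=D(u_{t+2}u_t-u_{t+1}^2)$ we see that
\begin{equation}\label{eq:tau}
\tau=\frac{u_{t+2}+Du_t}{u_{t+1}}=\frac{u_{t+1}^2+Du_t^2+AD^{t+1}}{u_tu_{t+1}}
\end{equation}
is independent of $t$. Thus $u_{t+2}=\tau u_{t+1}-Du_t$.

Let $G\in K^\times$. For $X=(X_1,X_2,\dotsc)\in T(K)$ and $s\geq1$, let $\phi_{s,X}$ be the frieze whose values on the seed $\Sigma_{2s}$ are
\[
(G^sX_1,\;G^sX_2,\;X_3,\;X_4,\dotsc).
\]
By Lemma~\ref{lem:seed}, the ratio $P_i^+/P_i^-$ of the seed $\Sigma_{2s}$ takes the value $y_i(X)\theta_i^s$ at this frieze, where
\begin{equation}\label{eq:theta}
\theta_1=\Big(\frac{D(X)}G\Big)^2,\qquad\theta_2=\theta_1^{-1},\qquad\theta_j=\Big(\frac{X_2^2}{GX_1^2}\Big)^{d_j}\quad\text{for }j\geq3.
\end{equation}
Note that neither $y_i(X)$ nor $\theta_i$ involves $X_i$.

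The next lemma converts an open condition on $\phi_{s,X}$ into an open condition on $X$ that does not depend on $s$.

\begin{lemma}\label{lem:padic}
Let $\xi\in T(\Q_p)$, and suppose that $|G|_p=\max(|\tau(\xi)|_p^2,|D(\xi)|_p)$. Then there is a point $\eta\in T(\Q_p)$ with $\eps_p(\eta)=\eps_p(\xi)$ and the following property. For each neighbourhood $\Omega$ of $\xi$ there are a neighbourhood $\Omega'$ of $\eta$ and an integer $L\geq1$ such that $\phi_{s,X}\in\Omega$ whenever $X\in\Omega'$ and $s$ is a positive multiple of $L$.
\end{lemma}
\begin{proof}
All limits are taken as $X\to\eta$ and $e\to\infty$, with $s$ a positive multiple of $e!$. In this limit $g^s\to1$ uniformly for $g$ in any profinite group. Write $A,D,\tau,u_t$ for values at $\xi$, and use primes for values at $\phi_{s,X}$. We will take $\eta_j=\xi_j$ for $j\geq3$, so that $A'\to A$ and $D'\to D$, and we must show that $(u_0',u_1')\to(u_0,u_1)$. By \eqref{eq:tau},
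\begin{equation}\label{eq:tauprime}
\tau'=\frac{X_2^2+D'X_1^2+A'D'(D'/G)^{2s}}{X_1X_2}.
\end{equation}

Suppose first that $|\tau|_p^2\leq|D|_p$, and take $\eta=\xi$. Then $D'/G$ is eventually a unit, so $\tau'\to\tau$. The linear recurrence gives
\[
\begin{pmatrix}u_0'\\u_1'\end{pmatrix}=(C'^2/G)^{-s}\begin{pmatrix}X_1\\X_2\end{pmatrix},\qquad\text{where }C'=\begin{pmatrix}0&1\\-D'&\tau'\end{pmatrix}.
\]
The limit of $C'^2/G$ has trace $(\tau^2-2D)/G\in\Z_p$ and determinant $D^2/G^2\in\Z_p^\times$, so it stabilises a lattice in $\Q_p^2$. The stabiliser is an open profinite subgroup of $\mathrm{GL}_2(\Q_p)$, and it eventually contains $C'^2/G$. Hence $(C'^2/G)^{-s}$ tends to the identity, as required.

Suppose now that $|\tau|_p^2>|D|_p$. Then $Y^2-\tau Y+D$ has roots $\lambda,\mu\in\Q_p$ with $|\lambda|_p=|\tau|_p>|\mu|_p$. We have $u_t=\alpha\lambda^t+\beta\mu^t$, where $\alpha\beta(\lambda-\mu)^2=AD\neq0$ by \eqref{eq:kron}. Take $\eta_1=\alpha$ and $\eta_2=\alpha\lambda$. Since $|D/G|_p<1$, equation \eqref{eq:tauprime} gives $\tau'\to\lambda+D/\lambda=\tau$. So eventually $u_t'=\alpha'\lambda'^t+\beta'\mu'^t$, with $\lambda'\to\lambda$ and $\mu'\to\mu$ in $\Q_p$. Putting $t=2s$ and $t=2s+1$, we find that
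\[
\alpha'=\Big(\frac G{\lambda'^2}\Big)^{s}\,\frac{X_2-\mu'X_1}{\lambda'-\mu'}\longrightarrow\alpha,
\]
because $G/\lambda'^2$ is a unit. Then $\beta'=A'D'/(\alpha'(\lambda'-\mu')^2)\to\beta$, and so $(u_0',u_1')\to(u_0,u_1)$.

Finally, the arrow multiplicities of $\Sigma_{2s}$ and $\Sigma_0$ agree modulo $2$, and $G^s$ is a square for even $s$. For such $s$ we obtain $\eps_p(\phi_{s,\eta})=\eps_p(\eta)$. Since $\phi_{s,\eta}\to\xi$, Lemma~\ref{lem:inv} gives $\eps_p(\eta)=\eps_p(\xi)$.
\end{proof}

\section{Choosing primes}\label{sec:primes}

This section contains the global part of the argument. Let $S$ and $c$ be as in Theorem~\ref{thm:main}, and let $G$ be a positive unit of $\Z[1/S]$.

\begin{proposition}\label{prop:global}
Let $\eta_v\in T(\Q_v)$, for $v\in S\cup\{\infty\}$, satisfy $\prod_v\eps_v(\eta_v)=1$. Let $\Omega_p'$ be a neighbourhood of $\eta_p$ for each $p\in S$, and let $L\geq1$. Then there are a point $X\in T(\Q)$, lying in every $\Omega_p'$ and with the same coordinate signs as $\eta_\infty$, and a positive multiple $s$ of $L$, such that $\phi_{s,X}$ takes values in $\Z[1/S]$.
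\end{proposition}

We need the following sieve result of Heath-Brown \cite[Lemma~1]{HB}. Let $a$ and $m$ be coprime integers with $16\mid m$ and $\gcd(a-1,m)=2$. Then there are $\gg x/(\log x)^2$ primes $q\leq x$ with $q\equiv a\pmod m$ such that $(q-1)/2$ is either prime or a product of two primes, each exceeding $((q-1)/2)^{1/4}$. We combine this with the counting argument of \cite{GuMu}.

\begin{lemma}\label{lem:artin}
Let $a$ and $m$ be as above, and let $\omega_1,\dots,\omega_7$ be multiplicatively independent squares in $\Q^\times$. Then there are infinitely many primes $q\equiv a\pmod m$ for which some $\omega_\kappa$ generates the group of nonzero squares modulo $q$.
\end{lemma}
\begin{proof}
Let $q\leq x$ be one of Heath-Brown's primes, at which all the $\omega_\kappa$ are units. The group of squares is cyclic and has at most two maximal subgroups, each of order at most $x^{3/4}$. If no $\omega_\kappa$ is a generator, then four of them lie in one maximal subgroup. These four have more than $x^{3/4}$ products with exponents in $[0,x^{3/16}]$, so two such products are congruent modulo $q$.

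Thus $q$ divides the numerator of $\omega-1$, where $\omega\neq1$ is a product of four of the $\omega_\kappa$ with exponents of absolute value at most $x^{3/16}$. There are $O(x^{3/4})$ such numerators, each with $O(x^{3/16})$ prime factors. This accounts for only $O(x^{15/16})$ primes $q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:global}]
Let $M$ be a positive common multiple of $16L$, the nonzero $b_{ij}$, and high powers of the primes in $S$. We choose the powers so that multiplying the mutable coordinates of $\eta_p$ by elements of $1+M\Z_p$ keeps it in $\Omega_p'$ and preserves $\eps_p$. By Lemma~\ref{lem:odd}, we can fix a walk in the odd graph that visits every mutable vertex and ends at a neighbour $\nu$ of the vertex $1$.

We choose primes one at a time using Dirichlet's theorem, each larger than $M$ and than all primes chosen before. Each is \emph{placed} at a mutable vertex $i$, meaning that it is made a factor of $X_i$. We call a prime $\ell$ placed at $i$ \emph{settled} if $y_i(X)\equiv-1\pmod\ell$. This makes sense because $y_i(X)$ does not involve $X_i$.

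\smallskip
\emph{Step 1.} For $i=1,\dots,r$, choose a unit $\sigma_i$ of $\Z[1/S]$ that has the same valuation as the $i$th coordinate $\eta_{p,i}$ of $\eta_p$, for each $p\in S$. Then choose a prime $\ell_i$ such that $X_i=\sigma_i\ell_i$ lies in $\eta_{p,i}(1+M\Z_p)$ for all $p\in S$.

From now on, coordinates will only be multiplied by numbers $-\ell$, where $\ell$ is a new prime with $-\ell\equiv1\pmod M$. So $X$ stays in $\Omega_p'$, and $\eps_p(X)=\eps_p(\eta_p)$. The number of such factors at $i$ is known in advance: one in Step 2, one for each visit of the walk in Step 3, and one more if $i=1$. We choose the sign of $\sigma_i$ so that the final value of $X_i$ has the required sign.

\smallskip
\emph{Step 2.} Since $\gcd(b_{1i},\dots,b_{ri})=1$, there are units $e_{ij}$ modulo $\ell_i$ with $y_i(X)\prod_{j\leq r}e_{ij}^{\,b_{ji}}\equiv-1\pmod{\ell_i}$. Multiply each mutable coordinate $X_j$ by $-\ell_j'$, where $-\ell_j'\equiv e_{ij}\pmod{\ell_i}$ for all $i$. Now $\ell_1,\dots,\ell_r$ are settled. We call $\ell_1',\dots,\ell_r'$ \emph{pending}.

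\smallskip
\emph{Step 3.} Follow the walk. On each visit to a vertex $j$, multiply $X_j$ by $-\ell$, where the new prime $\ell$ is chosen as follows. For each pending prime $\pi$ placed at a vertex $i$ with $b_{ji}$ odd, we require that
\[
(-\ell)^{b_{ji}}y_i(X)\equiv-1\pmod\pi .
\]
This is soluble, because $\pi\equiv-1\pmod M$ implies that $\gcd(b_{ji},\pi-1)=1$. Modulo every other prime chosen so far we require that $-\ell\equiv1$. The primes $\pi$ are then settled and cease to be pending, the primes settled earlier stay settled, and $\ell$ becomes pending.

The walk visits a neighbour of every vertex, and each prime placed during the walk is settled at the next visit. So at the end only the last prime, placed at $\nu$, is pending. The number $y_\nu(X)$ is fixed before this prime is chosen, and it is not $1$, because $\ell_1$ occurs in it to the power $b_{1\nu}$. We take the last prime so large that $y_\nu(X)\not\equiv1$ modulo it.

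Carry out Step 3 seven times, each time starting from the result of Step 2, and counting the primes of earlier runs among those chosen so far. We obtain points $X^{(1)},\dots,X^{(7)}$ with pending primes $\pi_1,\dots,\pi_7$. Every prime chosen before $\pi_\kappa$ is smaller than $\pi_\kappa$, and every prime chosen later is $-1$ modulo $\pi_\kappa$. Hence $\pi_\kappa\nmid\ell-1$ for each chosen prime $\ell$.

The squares $\omega_\kappa=(D(X^{(\kappa)})/G)^2$ are multiplicatively independent. Indeed, each run places a prime at a vertex $j$ with $d_j>0$, and that prime is a factor in no other run.

\smallskip
\emph{Step 4.} Let $M'$ be the product of $M$, all chosen primes other than $\pi_1,\dots,\pi_7$, and the numbers $\ell-1$ for all chosen primes $\ell$. Then $M'$ is coprime to each $\pi_\kappa$. The conditions
\[
q\equiv-1\pmod{M'},\qquad(-q)^{b_{1\nu}}y_\nu(X^{(\kappa)})\equiv-1\pmod{\pi_\kappa}\quad\text{for }\kappa=1,\dots,7,
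\]
define an invertible residue class $a$ modulo $m=M'\pi_1\dotsm\pi_7$. We have $a\not\equiv1\pmod{\pi_\kappa}$, since $y_\nu(X^{(\kappa)})\not\equiv1$. Therefore $\gcd(a-1,m)=2$.

By Lemma~\ref{lem:artin}, there are a large prime $q$ in this class and an index $\kappa$ such that $\omega_\kappa$ generates the squares modulo $q$. Let $X$ be obtained from $X^{(\kappa)}$ by multiplying the first coordinate by $-q$. All primes placed in $X$, except perhaps $q$, are settled, and $\theta_1=\omega_\kappa$ in \eqref{eq:theta}.

\smallskip
\emph{Step 5.} Let $\ell$ be a prime outside $S$. By \eqref{eq:sign} and \eqref{eq:hilbert}, we have $\eps_\ell(X)=1$ if $\ell$ has not been placed in $X$, and
\[
\eps_\ell(X)=\Big(\frac{-y_i(X)}\ell\Big)
\]
if it has been placed at $i$. Thus $\eps_\ell(X)=1$ for $\ell\neq q$. The product of $\eps_v(X)$ over $S\cup\{\infty\}$ is $1$ by hypothesis, so reciprocity gives $\eps_q(X)=1$. In other words, $-y_1(X)$ is a square modulo $q$. The group of squares is generated by $\theta_1$, and its order $(q-1)/2$ is coprime to $M'$. Hence there is a positive multiple $s$ of $M'$ with $y_1(X)\theta_1^s\equiv-1\pmod q$.

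If $\ell\neq q$ is placed at $i$, then $\theta_i$ is a unit at $\ell$ and $\ell-1$ divides $s$. Consequently,
\[
y_i(X)\theta_i^s\equiv-1\pmod\ell
\]
for every prime $\ell$ placed at any vertex $i$, including $q$.

Now consider the values of $\phi_{s,X}$ on the seed $\Sigma_{2s}$, at a prime $\ell\notin S$. Either they are all units, or exactly one of them, $x_i$, has valuation $1$ and the others are units. In the second case the last congruence shows that $\ell$ divides $P_i$, so $x_i'=P_i/x_i$ is $\ell$-integral. By Lemma~\ref{lem:chart}, with $E=\emptyset$ or $E=\{i\}$, all values of $\phi_{s,X}$ are $\ell$-integral.
\end{proof}

\section{Strong approximation}\label{sec:main}

We now prove Theorems~\ref{thm:main} and~\ref{thm:lift}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose points $\xi_p\in\Omega_p$; for the second assertion, take the given ones. After a perturbation, which preserves $\eps_p$, they lie in $T(\Q_p)$. Let $G$ be the positive unit of $\Z[1/S]$ whose absolute value at each $p\in S$ is as required in Lemma~\ref{lem:padic}. That lemma provides points $\eta_p$, neighbourhoods $\Omega_p'$, and an integer $L$ that serves for all $p\in S$.

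Next we choose $\eta_\infty$. At the point with mutable coordinates $(-1)^{e_1},\dots,(-1)^{e_r}$, we have $\eps_\infty=(-1)^{f}$, where $f$ is the sum of $\sum_{i<j\leq r}b_{ij}e_ie_j$ and terms of degree at most $1$. Some $b_{ij}$ here is odd, so $\eps_\infty$ takes both values. We can therefore arrange that $\eps_\infty(\eta_\infty)=\prod_{p\in S}\eps_p(\eta_p)$. Under the hypotheses of the second assertion we take $\eta_\infty$ positive.

Proposition~\ref{prop:global} now gives a frieze $\phi_{s,X}$ over $\Z[1/S]$, and it lies in every $\Omega_p$ by Lemma~\ref{lem:padic}. If $\eta_\infty$ is positive, then this frieze is positive on $\Sigma_{2s}$, and hence on every seed, by the exchange relations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
An integer lift gives a lift to each $\Z_p$. If it is positive, then $\eps_\infty=1$, and $\eps_p=1$ for odd $p$ by Lemma~\ref{lem:local}(iii). Reciprocity then gives $\eps_2=1$. So the conditions are necessary.

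Conversely, let $S$ be the set of primes dividing $2N$, and let $\phi_p$ be the given lifts. If $N$ is odd, let $\phi_2$ be the frieze that equals $1$ on a cluster, which has sign $1$. Let $\Omega_p$ consist of the friezes over $\Z_p$ that lie in $T(\Q_p)$ and are congruent to $\phi_p$ modulo $4N$. By Lemma~\ref{lem:local}, these sets are open and nonempty, and on them $\prod_{p\in S}\eps_p$ equals the sign of $\phi_2$. The frieze provided by Theorem~\ref{thm:main} is integral at every prime and reduces to $\F$. It can be chosen positive when the sign is $1$.
\end{proof}

\section{Lifting $\SL_k$-friezes}\label{sec:slk}

In this section we prove Theorem~\ref{thm:slk} and Corollary~\ref{cor:dense}. We first identify tame $\SL_k$-friezes with friezes on a quiver. This is known over fields and over $\Z$ \cite{MOST,BFGST,PS}; we give the details because we need it over other rings.

\begin{lemma}\label{lem:path}
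For any ring $R$, the formula $m_{i,j}=\det(v_j,\dots,v_{j+k-2},v_i)$ gives a bijection from $\SL_k(R)$-orbits of paths \eqref{eq:path} to tame $\SL_k$-friezes of width $n$.
\end{lemma}
\begin{proof}
Given a path, let $f_j$ be the linear form $\det(v_j,\dots,v_{j+k-2},\,\cdot\,)$. The forms $f_j,\dots,f_{j+k-1}$ have a unitriangular matrix of values on $v_{j+k-1},\dots,v_{j+2k-2}$, so they have determinant $1$. It follows that $m_{i,j}=f_j(v_i)$ is a frieze. The element $(f_1,\dots,f_k)$ of $\SL_k(R)$ maps $v_i$ to $(m_{i,1},\dots,m_{i,k})$, so the frieze determines the orbit.

Conversely, given a frieze, put $v_i=(m_{i,1},\dots,m_{i,k})$. In a contiguous $(k+1)\times(k+1)$ block, the first and last columns are each a unique linear combination of the other columns. Two blocks in the same columns that share $k$ rows give the same coefficients. Hence $m_{i,j}=f_j(v_i)$ for some linear forms $f_j$, any $k$ consecutive ones of which form a basis. The rows of $0$'s and $1$'s show that
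\[
f_j=\det(v_j,\dots,v_{j+k-2},\,\cdot\,)=\det(\,\cdot\,,v_{j+n},\dots,v_{j+n+k-2})=(-1)^{k-1}f_{j+n}.
\]
For $0\leq i-j\leq k-1$ we have $m_{i+n,j+n}=m_{i,j}$, so $f_j(v_{i+n})=(-1)^{k-1}f_j(v_i)$. Therefore $v_{i+n}=(-1)^{k-1}v_i$.
\end{proof}

Thus a frieze is the same as a $k\times n$ matrix whose first $k$ columns form the identity and whose $n$ cyclically consecutive Pl\"ucker coordinates are $1$.

Scott \cite{Sc} proved that the homogeneous coordinate ring of the complex Grassmannian $\mathrm{Gr}(k,n)$ is a cluster algebra. The consecutive Pl\"ucker coordinates are its frozen variables, and the other Pl\"ucker coordinates are cluster variables. It has a seed of Pl\"ucker coordinates whose quiver $Q_{k,n}$ has a connected mutable part without multiple arrows. It is of finite type exactly when $(k-2)(n-k-2)<4$, and of infinite mutation type exactly when $(k-2)(n-k-2)>4$ \cite[Proposition~12.11]{FST}. It is locally acyclic by \cite{MS}.

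\begin{lemma}\label{lem:grass}
Over any ring, tame $\SL_k$-friezes of width $n$ correspond bijectively to friezes on $Q_{k,n}$. The correspondence respects reduction and positivity.
\end{lemma}
\begin{proof}
A cluster variable $f$ is an $\SL_k$-invariant polynomial in the entries of a generic $k\times n$ matrix $V$. By the Laurent phenomenon, it is also an integer polynomial divided by a product of minors. So it has integer coefficients, by Gauss's lemma.

Let $V_0$ consist of the first $k$ columns of $V$, and let $\Delta=\det V_0$. Then $f(V)=f(\operatorname{diag}(\Delta,1,\dots,1)V_0^{-1}V)$. The $k(n-k)$ nonconstant entries of $V_0^{-1}V$ are, up to sign, Pl\"ucker coordinates divided by $\Delta$. Hence $\A$ is the polynomial ring over $\Z$ in these entries and $\Delta$, with the frozen variables inverted. This gives the bijection. The two notions of positivity agree because some seed consists of Pl\"ucker coordinates.
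\end{proof}

So Theorem~\ref{thm:lift} applies to $\SL_k$-friezes when $(k-2)(n-k-2)>4$. For coprime $k$ and $n$ its local lifting conditions always hold.

\begin{lemma}\label{lem:smooth}
If $k$ and $n$ are coprime, then every tame $\SL_k$-frieze of width $n$ over $\Z/p^a\Z$ lifts to $\Z_p$.
\end{lemma}
\begin{proof}
Lift the $k\times n$ matrix arbitrarily. Its consecutive Pl\"ucker coordinates lie in the group $U=1+p^a\Z_p$. Multiplying the $j$th column by $\lambda_j\in U$, for each $j$, and the first row by $\mu\in U$ multiplies the $i$th of these coordinates by $\mu\lambda_i\dotsm\lambda_{i+k-1}$, with indices modulo $n$. The image of the corresponding map $\Z^{n+1}\longrightarrow\Z^n\cong\Z[Y]/(Y^n-1)$ is the ideal generated by $1+Y+\dots+Y^{k-1}$ and $1+Y+\dots+Y^{n-1}$. This is the unit ideal, by Euclid's algorithm. Hence we can rescale so that all $n$ coordinates equal $1$.
\end{proof}

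\begin{proof}[Proof of Theorem~\ref{thm:slk}]
When $4\mid N$, let $\eps(\F)$ be the sign of any lift to $\Z_2$ of $\F$ modulo $4$. The integer friezes with values $(1,1,\dots,1)$ and $(-1,1,\dots,1)$ on a cluster have signs $1$ and $(-1,-1)_2=-1$, so both signs occur. Theorem~\ref{thm:lift} and Lemma~\ref{lem:smooth} now give (i) and (iii), and they give (ii) for odd $N$.

To complete (ii), we must lift a given frieze over $\Z/2\Z$ to a frieze over $\Z_2$ of sign $1$. Choose an adapted seed with $E$ as small as possible. If $E$ is empty, take the frieze that equals $1$ on this seed. Otherwise, $x_i'\equiv0\pmod2$ for each $i\in E$, since if not we could shrink $E$ by mutating at $i$.

Take any lift to $\Z_2$. It satisfies $P_i=x_ix_i'\equiv0\pmod4$ for $i\in E$. Keeping its values $x_j$ modulo $4$ for $j\notin E$, we use Lemma~\ref{lem:chart} to define two friezes over $\Z/4\Z$. In the first, $x_i=x_i'=0$ for all $i\in E$. The second is the same except that $x_i=x_i'=2$ for one $i\in E$. Both reduce to the given frieze, and both lift to $\Z_2$ by Lemma~\ref{lem:smooth}. By \eqref{eq:split} and \eqref{eq:two} their signs are opposite, so one has sign $1$.

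Finally, suppose that $(k-2)(n-k-2)<4$. We adapt an argument of Muller \cite{Mu2}. The cluster algebra is of finite type, so some seed has a bipartite Dynkin quiver as its mutable part \cite{FZ2}. Mutating alternately at the two colour classes gives a periodic sequence of seeds, in which the values of a frieze satisfy $x_ix_i'=1+\prod_{j\sim i}x_j$.

Consider an integer frieze in which no cluster variable vanishes, and let $h_i\geq0$ be the sum of $\log|x_i|$ over one period. Since $|x_ix_i'|\leq2\prod_{j\sim i}|x_j|$, the numbers $2h_i-\sum_{j\sim i}h_j$ are bounded above independently of the frieze. The Cartan matrix is positive definite, so the $h_i$ are bounded, and there are only finitely many such friezes. On the other hand, there are finitely many cluster variables, each a nonzero Laurent polynomial. So the number of friezes over $\Z/p\Z$ in which none of them vanishes tends to infinity with $p$. For large $p$ these cannot all lift to $\Z$.
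\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Let $f$ be a nonzero rational Laurent polynomial in $r$ variables. Apply Theorem~\ref{thm:main} with $S=\{2,3\}$, with $\Omega_2=(1+4\Z_2)^r$, and with $\Omega_3$ the set of points of $(\Z_3^\times)^r$ at which $f\neq0$. Here $\eps_2=\eps_3=1$. We obtain a positive frieze with $f\neq0$, and it is integral at $2$ and $3$ by the Laurent phenomenon. This proves density.

The entries between the rows of $1$'s of an $\SL_k$-frieze are the values of finitely many cluster variables $x$, each a nonconstant function. For the second assertion, take $f$ to be the product of the functions $x-j$, where $j$ runs over the positive integers up to the given bound.
\end{proof}

\section{Products of elementary matrices}

We finish by proving Theorem~\ref{thm:18}. For $i=1,2$, let $B_i(z)\in\SL_3$ have the block $\left(\begin{smallmatrix}z&-1\\1&0\end{smallmatrix}\right)$ in rows and columns $i$ and $i+1$, and agree with the identity elsewhere. It is an elementary matrix times the signed permutation matrix $B_i(0)$. For a word $\beta=i_1\dotsm i_m$, let $B_\beta(z)=B_{i_1}(z_1)\dotsm B_{i_m}(z_m)$. Let $\Delta_i$ denote the leading principal minor of size $i$.

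We use the following result of Shen and Weng \cite{SW}; see \cite[Section~4]{GKSS} for these coordinates. If both letters occur in $\beta$, then $\mathbb{C}[z_1,\dots,z_m]$, with $\Delta_1(B_\beta(z))$ and $\Delta_2(B_\beta(z))$ inverted, is a cluster algebra with these two minors as frozen variables. It has a seed with variables $\Delta_{i_a}(B_{i_1}(z_1)\dotsm B_{i_a}(z_a))$, for $a=1,\dots,m$. A position $a$ is mutable if its letter occurs again, next at the position $a^+$. Two mutable positions $a<b$ are joined by a single arrow if $b=a^+$ or $a<b<a^+<b^+$, and are otherwise not joined.

The seed is defined over $\Q$, so the same equality of rings holds over $\Q$. The cluster algebra is locally acyclic over $\mathbb{C}$ \cite[Theorem~7.13]{CGGLSS}. This is all that the proof of Lemma~\ref{lem:local}(i) requires, because the field $\Q_p$ embeds in $\mathbb{C}$.

\begin{proof}[Proof of Theorem~\ref{thm:18}]
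Let $\gamma=112211222$. Its mutable quiver is a tree, consisting of the paths $1,2,5$ and $3,4,7,8$ joined by an edge between $2$ and $4$. This tree is neither a Dynkin nor an extended Dynkin diagram, so its mutation class is infinite \cite{BuRe}. For any word $\delta$, the mutable quiver of $\delta\gamma$ contains this tree as a full subquiver, and it is connected through the arrows between $a$ and $a^+$. Hence the quiver of $\delta\gamma$ is admissible.

Let $g\in\SL_3(\Z)$. Let $W$ be the scheme of pairs $(l,z)$, with $l$ lower unitriangular and $z=(z_1,\dots,z_9)$, such that $\Delta_1=\Delta_2=1$ at $g\,l\,B_\gamma(z)$.

This scheme has a point over each $\Z_p$. Indeed, by adding later columns of $g$ to earlier ones we can make both minors of $gl$ units. Right multiplication by $B_i(z)$ replaces $\Delta_i$ by $z\Delta_i$ plus a term independent of $z$, and it fixes the other minor. So we can choose $z_1,\dots,z_9$ in turn to make each new minor equal to $1$.

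Over $\Q$, use the Bruhat decomposition to write $g=b\,B_\delta(0)\,l_0$, where $\delta$ is a reduced word, $b$ is lower triangular, and $l_0$ is lower unitriangular. Splitting a unipotent group into its root subgroups gives a unique factorisation $B_\delta(0)\,l_0\,l=l'B_\delta(z')$, where $l'$ lies in a product of lower triangular root subgroups. The map $l\longmapsto(l',z')$ is an isomorphism of affine spaces over $\Q$, and the equations of $W$ become $\Delta_i(B_{\delta\gamma}(z',z))=\Delta_i(b)^{-1}$. So over $\Q$ the scheme $W$ is the product of an affine space and the space of friezes on the quiver of $\delta\gamma$ with coefficients $c_i=\Delta_i(b)^{-1}$.

Choose a finite set of primes $S$ containing $2$ such that the $c_i$ are units of $\Z[1/S]$, and such that the coordinates of $(l,z)$ are polynomials over $\Z[1/S]$ in the entries of $l'$ and in cluster variables. For $p\in S$, the set $W(\Z_p)$ is open and nonempty in $W(\Q_p)$. By Lemma~\ref{lem:local}(i), it contains a product of nonempty open subsets of the affine space and of a torus $T_\Sigma(\Q_p)$. The Chinese remainder theorem and Theorem~\ref{thm:main} now give a point $(l,z)\in W(\Z)$.

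Since both minors are $1$, we have $g\,l\,B_\gamma(z)=l_1u_1$, with $l_1$ and $u_1$ lower and upper unitriangular integer matrices. Also $B_\gamma(z)=Hw$, where $H$ is a product of nine elementary matrices and $w=B_\gamma(0)$ is a signed permutation matrix. Therefore
\[
gw=l_1u_1\cdot w^{-1}H^{-1}l^{-1}w
\]
is a product of at most $3+3+9+3=18$ elementary matrices. As $w$ does not depend on $g$, the matrix $gw$ is an arbitrary element of $\SL_3(\Z)$.
\end{proof}

\end{document}
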